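\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\real}{Re}
\def\CC{\mathbb{C}} \def\RR{\mathbb{R}} \def\ZZ{\mathbb{Z}} \def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m} \def\VV{\mathbb{V}}
\def\FF{\mathcal{F}} \def\GG{\mathcal{G}} \def\KK{\mathcal{K}} \def\cS{\mathcal{S}}
\def\pp{\mathsf{p}} \def\gh{\widehat{\Gamma}} \def\ol{\overline}

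\begin{document}
\title[Positivity of the Gamma real structure]{Positivity of the Gamma real structure for Fano toric complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the small quantum connection of a Fano toric complete intersection, with the real structure defined by the $\gh$-class, is pure and polarized on the whole cohomology at every ambient K\"ahler parameter. The equations need not be nef and no mirror is used: the positivity comes from the Hodge--Riemann relations on finite-dimensional truncations of the loop space.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
The \textit{$\gh$-integral structure} of Iritani \cite{IZ} and Katzarkov, Kontsevich and Pantev \cite{KKP} is a lattice of flat sections of the quantum connection of a Fano manifold $X$. It is built from $K$-theory and the class $\gh_X=\prod_i\Gamma(1+\delta_i)$, where the $\delta_i$ are the Chern roots of $X$. Its definition takes place at the regular singular point, and the Gamma conjectures \cite{GGI} predict that it also governs the irregular one. For the underlying real structure there is a prediction which needs neither semisimplicity nor exceptional collections. It originates in the $tt^*$-geometry of Cecotti and Vafa \cite{CV}, and we state it in the language of Hertling \cite{Hertling} and Iritani \cite{Itt}.

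\begin{conjecture}\label{conj}
For every Fano manifold $X$ and every $\tau\in H^2(X;\CC)$, the quantum connection at $\tau$ with its $\gh$-real structure is pure and polarized.
\end{conjecture}

Concretely, a loop of matrices made from the Gromov--Witten invariants of $X$ and the class
\begin{equation}\label{gamma}
\gamma:=\prod_i\frac{\Gamma(1+\delta_i)}{\Gamma(1-\delta_i)}
\end{equation}
should have a positive definite Birkhoff factorization (Definition \ref{ppdef}). The factorization then gives a global solution of the $tt^*$-equations.

By a \textit{Fano toric complete intersection} we mean a smooth complete intersection $X$ in a projective simplicial toric variety $Y$, disjoint from the orbifold locus, whose adjunction class is ample on $Y$. See Section \ref{notationX} for the exact hypotheses. No positivity is imposed on the degrees of the equations.

\begin{theorem}\label{main}
Let $X\subseteq Y$ be a Fano toric complete intersection. Then Conjecture \ref{conj} holds on all of $H^{\bullet}(X)$, for every $\tau$ in the image of $H^2(Y;\CC)$.
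\end{theorem}

\begin{corollary}\label{stokes}
For such $X$ and $\tau$, the Stokes structure of the quantum connection on $H^{ev}(X)$ is compatible with the $\gh$-real structure.
\end{corollary}

Corollary \ref{stokes} is the compatibility conjectured in \cite{KKP}, with $\RR$ in place of $\mathbb{Q}$.

Iritani \cite{Itt} proved purity and polarization near the large radius limit. For toric Fano manifolds, Conjecture \ref{conj} follows from his mirror theorem \cite{IZ} and a theorem of Sabbah \cite{Sabbah}; see also Reichelt and Sevenheck \cite{RS1}, and Guest \cite{Guest} for projective spaces. For complete intersections of nef divisors, the ambient part of the cohomology was treated through Landau--Ginzburg models and GKZ systems by Iritani \cite{Iper}, Reichelt and Sevenheck \cite{RS2}, and Mochizuki \cite{MGKZ}. Integral statements on Stokes structures are known for some of our varieties, including Fano complete intersections in projective spaces (Sanda and Shamoto \cite{SS}) and Milnor hypersurfaces (Hu, Ke, Li and Song \cite{HKLS}). Theorem \ref{main} adds the non-ambient classes, even and odd, and equations which are not nef.

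In Chow's proof of Gamma conjecture I for flag varieties \cite{Chow}, the positivity behind the $\gh$-class comes from the mirror. Here it comes from the A-model. The idea that the quantum connection is the equivariant cohomology of the loop space is due to Givental \cite{Givental}; see also \cite{CJS, Ifloer}. The interpretation of $\gh_X$ as a regularized Euler class on that space is explained by Galkin and Iritani \cite{GI}. We add Hodge theory to this picture. The class $\gamma$ appears as the ratio of the Euler classes of the negative and positive modes, and the polarization is a limit of Hodge--Riemann relations.

\begin{remark}
We fall short of the general conjectures in two ways. We do not prove Conjecture \ref{conj} for all Fano manifolds, because our truncations of the loop space require complete intersection equations in Cox coordinates. Also, the method says nothing about the rationality of the Stokes data.
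\end{remark}

\subsection{Outline of proof}
There are three steps.

\medskip
\noindent\underline{\textit{Step (1)}} For a smooth projective variety with a $\Gm$-action and an ample equivariant class $L$, the equivariant pairing $\int e^Lu\,\ol{v}$ has alternating signs along the degree filtration (Proposition \ref{HR}). After a modification of the pairing, this stays true if we keep only the fixed components whose moment map values lie in a given box (Proposition \ref{window}).

\medskip
\noindent\underline{\textit{Step (2)}} We replace the Cox coordinates of $Y$ by Laurent polynomials of bounded degree, and impose only the low Fourier modes of the equations of $X$. The resulting variety may be very singular. But over a box of size $R$ its fixed components are copies of $X$, it is smooth along them, and the spaces of broken orbits between them are quasimap spaces. Step (1) then gives a polarized finite-dimensional approximation of the quantum connection.

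\medskip
\noindent\underline{\textit{Step (3)}} We let $R\to\infty$. The approximations converge if the K\"ahler class grows like $2(\log R)\,c_1(X)$, which is allowed because $X$ is Fano. Varying the K\"ahler class produces a Toda flow, and convexity along this flow over a time of order $\log R$ shows that the limit does not degenerate.

\subsection{Organization of paper}
Section \ref{secnotation} fixes notation. Section \ref{secA} recalls the fundamental solution and the $\gh$-real structure. Sections \ref{secHR}, \ref{secloop} and \ref{secest} carry out Steps (1), (2) and (3). Section \ref{secfinal} proves Theorem \ref{main} and Corollary \ref{stokes}. Appendix \ref{app} contains the facts about the Toda flow.

\section{Notation}\label{secnotation}
\subsection{Notation for $X$}\label{notationX}
Let $T$ be a torus of rank $r$ with cocharacter lattice $\Lambda$. Let $V$ be a $T$-module with coordinates $x_i$ of weights $\rho_i\in\Lambda^*$, and let $f_a\in\CC[V]$ be finitely many homogeneous polynomials of weights $\sigma_a$. Put
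\[\kappa:=\sum_i\rho_i-\sum_a\sigma_a .\]
Our hypotheses are the following.
\begin{enumerate}
\item $\CC[V]^T=\CC$, and $\kappa$ lies in an open GIT chamber $\KK\subset\Lambda^*_{\RR}$. Thus $Y:=V^{ss}/T$ is a projective simplicial toric variety on which every element of $\KK$ is ample.
\item The zero scheme $Z\subseteq V$ of the $f_a$ is a variety whose codimension is the number of equations. Along $Z^{ss}\neq\emptyset$, the torus $T$ acts freely and the $df_a$ are linearly independent.
\end{enumerate}
Put $X:=Z^{ss}/T$ and $n:=\dim X$. An element of $\Lambda^*_{\CC}$ and its class in $H^2(X;\CC)$ get the same name. Thus $c_1(X)=\kappa$. We call $\beta\in\Lambda$ \textit{effective} if $\KK\cdot\beta\geqslant0$. Fix a norm on $\Lambda_{\RR}$. For $\omega$ in a compact subset of $\KK$ and $\beta$ effective, we have $\omega\cdot\beta\geqslant c|\beta|$ with a constant $c>0$.

\subsection{Notation for cohomology}
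Fix $\nu\in\ZZ$. For a smooth projective variety $F$, put
\[H_{\nu}(F):=\bigoplus_pH^{p,p-\nu}(F),\qquad (u,v)_F:=\sqrt{-1}^{\,-\nu^2}\int_Fu\,\ol{v}.\]
This form is Hermitian. If $L$ is ample and $u\in H^{p,p-\nu}(F)$ is primitive and non-zero, the Hodge--Riemann relations say that $(-1)^p(L^{\dim F-2p+\nu}u,u)_F>0$. Let $\pp$ act on $H^{p,p-\nu}$ by $p$. We abbreviate $H:=H_{\nu}(X)$. All our operators preserve $\nu$, so we treat one $\nu$ at a time.

We write $\CC_k$ for the character of $\Gm$ of weight $k$, and $z:=c_1^{\Gm}(\CC_1)$.

\section{A-model}\label{secA}
\subsection{Fundamental solution}
Let $Q_{0,2}(X,\beta)$ be the moduli stack of $0^+$-stable quasimaps to $[Z/T]$ of genus zero and degree $\beta\in\Lambda$ with two markings \cite{CKM}. Their domains are chains of rational curves.

\begin{definition}
Put $S_0:=\mathrm{id}_H$ and, for $\beta\ne0$,
\[S_{\beta}(a):=-\ev_{2*}\left(\frac{\ev_1^*a}{1+\psi_2}\cap[Q_{0,2}(X,\beta)]^{vir}\right).\]
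Put $S(q):=\sum_{\beta}q^{\beta}S_{\beta}$. Define $S^{GW}(q)$ in the same way using stable maps. Only effective $\beta$ contribute.
\end{definition}

\begin{lemma}\label{wallcross}
We have $S(q)=e^{c(q)}S^{GW}(q)$, where $c(q)$ is a linear combination of the $q^{\beta}$ with $\beta$ effective and $\kappa\cdot\beta=1$.
\end{lemma}
\begin{proof}
We use the wall-crossing formula conjectured by Ciocan-Fontanine and Kim and proved by Zhou \cite[Section 1.11]{Zhou}. Up to terms of degree at most one in the insertions, it says that the genus zero quasimap potential is the Gromov--Witten potential with its argument translated by $[zI-z]_+$, evaluated at $z=-\psi$. Here $I$ is the small $I$-function. The coefficient of $q^{\beta}$ in $zI$ is homogeneous of degree $1-\kappa\cdot\beta\leqslant0$ for $\beta\neq0$. Hence the translation is a multiple of the unit class, with coefficient of the stated form. Now apply the string equation.
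\end{proof}

\begin{lemma}\label{growth}
For every $C>0$ we have $\sum_{\beta}e^{C|\beta|}\|S_{\beta}\|<\infty$. The same holds for the coefficients of $S(q)^{-1}$.
\end{lemma}
\begin{proof}
It suffices to treat $S^{GW}$. Since $X$ is Fano, quantum multiplication by $\kappa$ is a polynomial in $q$. So the quantum differential equation expresses $(\kappa\cdot\beta)S^{GW}_{\beta}$, up to a commutator with $\kappa\cup-$, through boundedly many earlier coefficients. By induction, $\|S^{GW}_{\beta}\|\leqslant C_1^{|\beta|+1}/\lfloor\epsilon|\beta|\rfloor!$ for some $C_1,\epsilon>0$; compare \cite[Lemma A.1]{Chow}. The inverse satisfies the dual equation.
\end{proof}

\subsection{The Gamma real structure}
Let $\tau\in\Lambda^*_{\CC}$. Put $q^{\beta}:=e^{\tau\cdot\beta}$ and $\omega:=-\tau-\ol{\tau}$. We write $q\zeta^{-\kappa}$ for the point with $(q\zeta^{-\kappa})^{\beta}=q^{\beta}\zeta^{-\kappa\cdot\beta}$.

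\begin{definition}\label{ppdef}
For $|\zeta|=1$ and $a,b\in H$, put
\begin{equation}\label{G}
G_{\tau}(\zeta)(a,b):=\Big(\gamma e^{\omega}S^{GW}(q\zeta^{-\kappa})\,\zeta^{\pp}a,\ S^{GW}(q(-\zeta)^{-\kappa})\,(-\zeta)^{\pp}b\Big)_X .
\end{equation}
We say that the $\gh$-real structure is \textit{pure and polarized} at $\tau$ if, for every $\nu$,
\begin{equation}\label{birkhoff}
G_{\tau}(\zeta)(a,b)=h_{\tau}\big(g(\zeta)a,\,g(-\zeta)b\big),
\end{equation}
where $g$ is a $GL(H)$-valued holomorphic function near the closed unit disc and $h_{\tau}$ is a positive definite Hermitian form.
\end{definition}

\begin{remark}\label{compare}
For even classes this is the definition of \cite{Itt}, written in a frame. The inverse of the fundamental solution at $z=-\zeta$ is $\zeta^{-\pp}e^{-\tau}S^{GW}(q\zeta^{-\kappa})\zeta^{\pp}$. On $|z|=1$, the conjugation defined by $\gh_X$ is
\[u\mapsto\prod_i\frac{\Gamma(1+\delta_i/z)}{\Gamma(1-\delta_i/z)}\,(-1)^{\deg/2}z^{n-\deg}\,\ol{u}.\]
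Substituting both into the pairing $\int_Xu(-z)v(z)$ gives $(-1)^{\nu/2}G_{\tau}$. The sign $(-1)^{\nu/2}$ is the Weil operator of $X$, and it is already needed near the large radius limit \cite{Itt}. Formula \eqref{G} includes this sign and makes sense for odd $\nu$ as well.
\end{remark}

\begin{remark}\label{replace}
By Lemma \ref{wallcross}, replacing $S^{GW}$ by $S$ multiplies $G_{\tau}$ by $\varphi(\zeta)\ol{\varphi(-\zeta)}$, where $\varphi(\zeta)=e^{-\ol{c(q)}\zeta}$. This factor can be absorbed in $g$. From now on, $G_{\tau}$ is defined with $S$.
\end{remark}

\section{Hodge--Riemann relations}\label{secHR}
This section does not involve $X$.

\subsection{Polarized filtrations}
\begin{definition}
Let $\VV$ be a finite-dimensional complex vector space with an increasing filtration $\FF_{\bullet}$, running from $0$ to $\VV$. A Hermitian form $Q$ \textit{polarizes} $\FF$ if, for every $k$, it is non-degenerate on $\FF_k$ and $(-1)^kQ$ is positive definite on $\FF_k\cap\FF_{k-1}^{\perp}$. We write $\Delta_k(Q)$ for the determinant of $Q|_{\FF_k}$ in a fixed basis. For a $Q$-self-adjoint operator $L$, we put $Q_L(u,v):=Q(e^Lu,v)$.
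\end{definition}

Polarization is an open condition on $(Q,\FF)$, and it persists in a connected family as long as no $\Delta_k$ vanishes. We will exclude zeros by combining two facts. First, if $L\FF_k\subseteq\FF_{k+1}$ for all $k$ and $Q_{sL}$ polarizes $\FF$ for $s$ in an open interval, then $|\Delta_k(Q_{sL})|$ is log-concave there (Lemma \ref{toda}). The second is the following.

\begin{lemma}\label{nozero}
Let $f\not\equiv0$ be real analytic on an open interval. If $|f|$ is a pointwise limit of positive log-concave functions, then $f$ has no zeros.
\end{lemma}
\begin{proof}
Every point lies between two points at which $f\neq0$. The log-concavity inequality for these three points passes to the limit.
\end{proof}

\begin{lemma}\label{classical}
Let $L$ be an ample real class on a smooth projective variety $F$. Filter $H_{\nu}(F)$ by $\FF_k=\bigoplus_{p\leqslant k}H^{p,p-\nu}$. Then $(e^L-,-)_F$ polarizes $\FF$. If $2k-\nu\leqslant\dim F$, then its determinant on $\FF_k$ equals
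\[\prod_{p\leqslant k}\det\Big((L^{\dim F-2p+\nu}-,-)_F\big|_{H^{p,p-\nu}}\Big)\]
up to a non-zero factor independent of $L$.
\end{lemma}
\begin{proof}
Decompose $H_{\nu}(F)$ into mutually orthogonal Lefschetz strings $u,Lu,\ldots,L^mu$. The Gram matrix of a string is $(L^mu,u)_F$ times $\big(1/(m-a-b)!\big)_{a,b}$. Vandermonde's formula gives
\[\det\left(\frac1{(m-a-b)!}\right)_{0\leqslant a,b\leqslant j}=(-1)^{j(j+1)/2}\prod_{a=0}^j\frac{a!}{(m-a)!}\qquad(j\leqslant m).\]
Both assertions follow.
\end{proof}

\subsection{Morse data}
\begin{definition}
A \textit{Morse datum} consists of
\begin{enumerate}
\item finitely many connected smooth projective varieties $F$, with integers $i_F$;
\item real classes $W_F\in\bigoplus_pH^{p,p}(F)$ whose degree zero terms have sign $(-1)^{i_F}$; and
\item an automorphism $\cS$ of $\VV:=\bigoplus_FH_{\nu}(F)$ which is block unitriangular for some ordering of the $F$.
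\end{enumerate}
We attach to it
\[Q(u,v):=\sum_F(W_Fu_F,v_F)_F,\qquad\FF^{sp}_k:=\bigoplus_{p+i_F\leqslant k}H^{p,p-\nu}(F),\qquad\FF_k:=\cS\FF_k^{sp}.\]
We \textit{restrict} a Morse datum to a subset of the $F$ by taking the corresponding submatrix of $\cS$. A collection $L=(L_F+w_F)_F$, with $L_F\in H^{1,1}(F;\RR)$ and $w_F\in\RR$, acts on $\VV$ by multiplication. We call it \textit{positive} if every $L_F$ is ample, and $w_{F'}<w_F$ whenever $F'\neq F$ and $\cS_{F'F}\neq0$.
\end{definition}

\begin{lemma}\label{large}
If $L$ is positive, then $Q_{sL}$ polarizes $\FF$ for $s\gg0$.
\end{lemma}
\begin{proof}
Use the coordinates $\hat u$ defined by $u_F=e^{-sw_F/2}s^{\pp-(\dim F+\nu)/2}\hat u_F$. As $s\to\infty$, the matrix $\cS$ tends to the identity. The form tends to the direct sum of the forms $(e^{L_F}-,-)_F$, multiplied by the degree zero terms of the $W_F$. Apply Lemma \ref{classical} and openness.
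\end{proof}

\subsection{Varieties with a $\Gm$-action}
Let $\GG$ be a smooth equidimensional projective variety with a $\Gm$-action. For a fixed component $F$, let $N_F^{\pm}$ be the parts of its normal bundle of positive and negative weight. The weight of a nef equivariant class does not increase from the source of an orbit to its sink. For an ample class it decreases strictly.

A \textit{broken orbit} from $F$ to $F'$ is an equivariant stable map from a two-pointed chain of $\PP^1$'s, sending the markings to $F$ and $F'$. Each $\PP^1$ carries the standard action of weight one, directed from the first marking to the second. Broken orbits form an open and closed substack $\mathcal{B}(F,F')$ of the fixed locus of $\ol{\mathcal{M}}_{0,2}(\GG)$, because a node can be smoothed within the fixed locus only if its two tangent weights cancel. So $\mathcal{B}(F,F')$ is proper and has a virtual class \cite{GP}. By equivariant Riemann--Roch, its virtual dimension is $\dim F+\rk N_F^+-\rk N_{F'}^+-1$.

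\begin{lemma}\label{flow}
For $a\in H^{p,p-\nu}(F)$ there is a class $\alpha_F(a)\in H_{\Gm}^{k,k-\nu}(\GG)$, with $k=p+\rk N_F^-$, such that $\alpha_F(a)|_F=e(N_F^-)a$ and
\[\alpha_F(a)|_{F'}=-e(N^-_{F'})\,\ev_{2*}\left(\frac{\ev_1^*a}{z+\psi_2}\cap[\mathcal{B}(F,F')]^{vir}\right)\qquad(F'\neq F).\]
\end{lemma}
\begin{proof}
We use the Seidel space, as in \cite{MT}. Let $E$ be obtained from two copies of $\GG\times\mathbb{A}^1$ by the gluing $(y,t)\mapsto(t^{-1}y,t^{-1})$. It has two commuting actions, given in the first chart by $(\lambda y,\lambda t)$ and $(\lambda y,t)$. The fiber $\GG_{\infty}\simeq\GG$ over $t=\infty$ is fixed by the first action. Let $\mathcal{B}$ be the space of broken orbits for the first action from $F\times0$ to $\GG_{\infty}$. Its virtual dimension is $\dim F+\rk N_F^+$. Put
\[\alpha_F(a):=\ev_{2*}(\ev_1^*a\cap[\mathcal{B}]^{vir}),\]
equivariantly for the second action. This class has the stated type.

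A point of $\mathcal{B}$ is a possibly empty broken orbit in $\GG\times0$, followed by a section $t\mapsto(ty,t)$. It is fixed by the second action if and only if $y$ lies in some $F'$. The fixed loci are therefore $F$ and the $\mathcal{B}(F,F')$. The invariant deformations of the section are unobstructed, and their moving part is $N^+_{F'}$. If the broken orbit is non-empty, the only other moving term is the smoothing of the last node, whose Euler class is $-z-\psi_2$. The virtual localization formula \cite{GP} gives the result.
\end{proof}

\begin{definition}\label{morseG}
The \textit{Morse datum of $\GG$} consists of the fixed components together with
\[i_F:=\rk N_F^-,\qquad W_F:=\frac{e(N_F^-)}{e(N_F^+)},\qquad\cS_{F'F}(a):=\frac{\alpha_F(a)|_{F'}}{e(N_{F'}^-)},\]
all evaluated at $z=1$.
\end{definition}

The map $u\mapsto\big(u|_F/e(N_F^-)\big)_F$ at $z=1$ embeds $H_{\Gm}^{k,k-\nu}(\GG)$ in $\VV$. Its image contains $\FF_k$, and has the same dimension by the Bia{\l}ynicki-Birula formula for Hodge numbers. So it equals $\FF_k$. Under this identification, $Q$ is $\sqrt{-1}^{\,-\nu^2}$ times the equivariant integral of $u\,\ol v$ at $z=1$. Also, $L\FF_k\subseteq\FF_{k+1}$ for every equivariant divisor class $L$.

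\begin{proposition}\label{HR}
If $L$ is an ample equivariant real class on $\GG$, then $Q_L$ polarizes $\FF$.
\end{proposition}
\begin{proof}
Fix $k$. Let $\GG_K\to\PP^K$ be the approximation of the Borel construction on which $z$ is the hyperplane class. For $K\gg0$ and $p\leqslant k$, we have $H^{p,p-\nu}(\GG_K)=\FF_p$. Given $s_1>0$, the class $z+sL/K$ is ample for $0<s<s_1$ and $K\gg0$. Its Lefschetz form on $H^{p,p-\nu}(\GG_K)$ is
\[Q\big((1+sL/K)^{K+\dim\GG-2p+\nu}u,v\big),\]
which tends to $Q_{sL}(u,v)$ as $K\to\infty$. By Lemmas \ref{classical} and \ref{toda}, applied to the ordinary cohomology of $\GG_K$, the product over $p\leqslant k$ of the absolute values of the determinants of these forms is log-concave in $s$. Its limit is $\big|\prod_{p\leqslant k}\Delta_p(Q_{sL})\big|$. This product is analytic in $s$ and is non-zero for $s\gg0$, by Lemma \ref{large}. By Lemma \ref{nozero} it has no zeros for $s>0$. So the polarization persists from large $s$ to $s=1$.
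\end{proof}

\subsection{Windows}
Let $M_1,\ldots,M_r$ be nef equivariant line bundles on $\GG$, and let $-l_i(F)$ be the weight of $M_i$ on $F$. Let $R$ be a positive integer with $l_i(F)\neq\pm R$ for all $i$ and $F$. Let $m_+>\dim\GG+1$ be even, and put $m_-:=(r+1)m_+$.

\begin{definition}
The \textit{window} is the restriction of the Morse datum of $\GG$ to the components with $|l_i(F)|<R$ for all $i$, with $W_F$ multiplied by
\[\prod_{i=1}^r\frac{(R+c_1^{\Gm}(M_i))^{m_+}}{(R-c_1^{\Gm}(M_i))^{m_-}}\bigg|_{F,\ z=1}.\]
\end{definition}

Call $F$ \textit{low} if some $l_i(F)<-R$. Call it \textit{high} if it is not low and some $l_i(F)>R$. The $l_i$ do not decrease along orbits, so $\cS$ preserves the sum $\VV^{high}$ over the high components, and the sum over the components which are not low. The filtration of the window is the one induced on the quotient of these two spaces. Hence equivariant divisor classes map $\FF_k$ to $\FF_{k+1}$ in the window too.

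\begin{proposition}\label{window}
Let $L$ be a nef equivariant real class on $\GG$ which is positive on the window. Then $Q_L$ polarizes the filtration of the window.
\end{proposition}
\begin{proof}
Suppose first that $L$ is ample. Let $(N_{\mu})$ be the list consisting of $m_+$ copies of $M_i^{-1}\otimes\CC_{-R}$ and $m_-$ copies of $M_i^{-1}\otimes\CC_R$, for each $i$. Let $\mathcal{P}\to\GG$ be the fiber product of the $\PP^1$-bundles compactifying the $N_{\mu}$. Their divisors at infinity $D_{\mu}$ are nef. Choose $\eta=\sum_{\mu}c_{\mu}D_{\mu}$ with generic $c_{\mu}>0$. Then $L+\eta$ is ample. The class $\eta$ vanishes on the zero section $\GG\subset\mathcal{P}$ and has non-zero weight on every other fixed component.

Consider the Morse datum of $\mathcal{P}$. For $F$ in the zero section, we replace the class of Lemma \ref{flow} by the pull-back of $\alpha_F(a)$ from $\GG$, multiplied by the classes of the zero divisors of those $N_{\mu}$ that have negative weight on $F$. This class has the same type and the same restriction to $F$. It is supported on components which can be reached from $F$ by broken orbits, since the weight of $N_{\mu}$ does not decrease along orbits of $\GG$. So the filtration is unchanged.

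\textit{Restriction to the zero section.} By Proposition \ref{HR}, the form $Q_{s(L+\eta)+t\eta}$ is polarizing for $s>0$ and $t\geqslant0$. Group the components by the weight $b$ of $\eta$, and rescale each group by $e^{tb/2}$. As $t\to\infty$, the blocks of $\cS$ between different groups decay exponentially. Hence
\[\Delta_k(Q_{s(L+\eta)+t\eta})=e^{Ct}\Big(\prod_b\Delta_k^b(s,t)+O(e^{-\epsilon t})\Big),\]
where $C$ and $\epsilon>0$ do not depend on $s$. Here $\Delta^b_k$ is the determinant for the restriction to the group $b$, with the scalar $e^{tb}$ removed from the form. It is a polynomial in $t$ whose coefficients are analytic in $s$, and it is not identically zero by Lemma \ref{large}.

The absolute value of the leading coefficient in $t$ of $\prod_b\Delta_k^b$ is thus a limit of log-concave functions of $s$. By Lemma \ref{nozero} it has no zeros for $s>0$. The factor $\Delta^0_k$ does not depend on $t$, so it has no zeros either. Together with Lemma \ref{large}, this shows that $Q_L$ polarizes the filtration $\FF^0$ of the restriction to the zero section.

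\textit{Restriction to the window.} On the components of the window, the weights of the $N_{\mu}$ have constant signs. So the datum just obtained restricts there to the window, except that all indices are raised by the even integer $rm_+$. Subtract $rm_+$ everywhere. The degrees $p+i_F$ then lie in $[0,\dim\GG]$ on the window. On high components they are at most $\dim\GG-m_+<-1$. On low components they are at least $m_--rm_+>\dim\GG$. Therefore
\[\FF^0_k=\FF_k^{window}\oplus\VV^{high}\qquad(-1\leqslant k\leqslant\dim\GG).\]
This sum is orthogonal, which proves the proposition for ample $L$.

In general, choose an ample $L_0$. Then $Q_{sL+\epsilon L_0}$ polarizes the window for $s,\epsilon>0$. Let $\epsilon\to0$ and apply Lemmas \ref{toda}, \ref{large} and \ref{nozero} once more.
\end{proof}

\section{Truncated loop space}\label{secloop}
\subsection{Construction}
Choose $\ell_1,\ldots,\ell_r\in\KK\cap\Lambda^*$ forming a basis of $\Lambda_{\RR}^*$, such that each $\ell_i/2$ is a character which is trivial on the stabilizers of the points of $V^{ss}$. For a positive odd integer $R$, put
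\[\Omega_R:=\{y\in\Lambda_{\RR}\mid|\ell_i\cdot y|<R\text{ for all }i\}.\]
Choose a positive integer $C_0$, independent of $R$, such that $|\rho_i\cdot y|$ and $|\sigma_a\cdot y|$ are at most $C_0R$ on $\Omega_R$. Put $D:=4C_0R$ and $D':=2C_0R$.

\begin{definition}
Let $V_R$ be the space of $V$-valued Laurent polynomials $x(t)=\sum_{|k|\leqslant D}x_kt^k$. Let $Z_R\subseteq V_R$ be defined by the vanishing of the coefficients of $t^k$ in all $f_a(x(t))$, for $|k|\leqslant D'$. The \textit{truncated loop space} is $\mathcal{L}_R:=Z_R^{ss}/T$, with $\Gm$ acting by $x(t)\mapsto x(\lambda t)$.
\end{definition}

The set of $T$-weights of $V_R$ is that of $V$. So $\mathcal{L}_R$ is projective, the elements of $\KK$ are ample on it, and each $\ell_i$ defines an equivariant line bundle $M_i$. Every fixed point has the form $x_i(t)=t^{\rho_i\cdot d}x_i^0$, with $x^0\in V^{ss}$ and a unique $d\in\Lambda_{\mathbb{Q}}$, which we call its \textit{level}. The element $e^{2\pi\sqrt{-1}d}$ of $T$ stabilizes $x^0$, so the $\ell_i\cdot d$ are even integers.

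At level $d$, the equivariant class attached to $\chi\in\Lambda^*_{\RR}$ restricts to $\chi-(\chi\cdot d)z$. We use the symbol $\hat d$ defined by
\[\chi\cdot\hat d:=\chi\cdot d-\chi\in H^{\bullet}(X),\]
and evaluate smooth functions at $\hat d$ by Taylor expansion at $d$.

Let $\mathcal{L}_R^{\circ}\subseteq\mathcal{L}_R$ be the smooth invariant open subset over which $T$ acts freely and the equations of $Z_R$ are transversal.

\begin{lemma}\label{smooth}
The fixed components with level in $\Omega_R$ are copies $X_d$ of $X$, one for each $d\in\Lambda\cap\Omega_R$. They lie in $\mathcal{L}_R^{\circ}$.
\end{lemma}
\begin{proof}
At a fixed point we have $f_a(x(t))=t^{\sigma_a\cdot d}f_a(x^0)$. Since $|\sigma_a\cdot d|\leqslant D'$, the equations of $Z_R$ say that $x^0\in Z^{ss}$. As $T$ acts freely on $Z^{ss}$, we get $d\in\Lambda$. Every $x^0\in Z^{ss}$ occurs because $|\rho_i\cdot d|\leqslant D$.

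The linearization of the equation with $k=\sigma_a\cdot d+w$ is $\sum_i\partial_if_a(x^0)\,\delta x_{i,\,\rho_i\cdot d+w}$. If $|k|\leqslant D'$, then $|\rho_i\cdot d+w|\leqslant D$ for all $i$, so all these variables are present. Transversality follows, one $w$ at a time, from the independence of the $df_a$.
\end{proof}

Let $\GG_R$ be an equivariant projective resolution of the closure of $\mathcal{L}_R^{\circ}$ which is an isomorphism over $\mathcal{L}_R^{\circ}$. It is equidimensional, of dimension $O(R)$. We form its window using the pull-backs of the $M_i$ and $m_+:=C_1R$, where $C_1$ is a large even integer independent of $R$. The components of the window are the $X_d$ with $d\in\Lambda\cap\Omega_R$.

\subsection{Broken orbits are quasimaps}
\begin{lemma}\label{quasimap}
For distinct $d,j\in\Lambda\cap\Omega_R$, we have $\mathcal{B}(X_d,X_j)\simeq Q_{0,2}(X,j-d)$, compatibly with the evaluation maps, the $\psi$-classes and the virtual classes.
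\end{lemma}
\begin{proof}
A family of two-pointed chains $C$ has a canonical $\Gm$-action of weight one. A $T$-bundle $P$ on $C$ of degree $j-d$ has a unique linearization with level $d$ at the first marking, and its level at the second marking is $j$. On either side of the claimed isomorphism, the degree of each component of $C$ is effective. Hence the levels at the nodes lie in $\Omega_R$. In particular, broken orbits lie in $\mathcal{L}_R^{\circ}$.

The weights of $H^{\bullet}(C,P\times^T\chi)$ lie between the extreme values of $\chi$ on the levels of the special points. For $\chi=\rho_i$ or $\sigma_a$, they therefore lie in $[-C_0R,C_0R]$. Consequently, summation over $k$ gives
\begin{equation}\label{fourier}
R\Gamma\Big(C,(P\times^T\chi)\otimes\bigoplus_{|k|\leqslant D''}\CC_k\Big)^{\Gm}\xrightarrow{\ \sim\ }R\Gamma(C,P\times^T\chi)\qquad(D''=D,D'),
\end{equation}
also in families. So equivariant sections of $P\times^TV_R$ correspond to arbitrary sections $x$ of $P\times^TV$, and the equations of $Z_R$ correspond to $f_a(x)=0$.

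At a special point, only one weight component of each $x_i$ can be non-zero. So $x$ is semistable there if and only if the equivariant section is. If this holds at all special points, then $x$ has finitely many base points, and the equivariant section is semistable everywhere, by openness and invariance. On both sides, stability means that every component has positive $\kappa$-degree. This identifies the two stacks.

The fixed part of the deformation theory of the domain is the deformation theory of two-pointed chains. Relative to it, the two obstruction theories come from the tangent complexes of $[Z_R/T]$ and $[Z/T]$, by applying $R\Gamma(C,-)^{\Gm}$ and $R\Gamma(C,-)$ respectively. Each complex has three terms, namely $\mathrm{Lie}(T)$, the variables and the equations. By \eqref{fourier} they agree term by term, compatibly with the differentials.
\end{proof}

\subsection{The Gamma class}
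For $s\in\Lambda_{\RR}^*$ and $y\in\Omega_R$, put $\phi_D(u):=\log\Gamma(D+1+u)-\log\Gamma(D+1-u)$ and
\begin{equation}\label{Phi}
\begin{split}
\Phi(y):={}&-s\cdot y+\sum_i\phi_D(\rho_i\cdot y)-\sum_a\phi_{D'}(\sigma_a\cdot y)\\
&+\sum_{i=1}^r\Big(m_+\log\big(1-\tfrac{\ell_i\cdot y}{R}\big)-m_-\log\big(1+\tfrac{\ell_i\cdot y}{R}\big)\Big).
\end{split}
\end{equation}

\begin{definition}\label{model}
On $\VV_R:=\bigoplus_{d\in\Lambda\cap\Omega_R}H$, define
\[(\cS u)_j:=\sum_dS_{j-d}u_d,\qquad\FF_k^{sp}:=\bigoplus_{p+\kappa\cdot d\leqslant k}H^{p,p-\nu},\qquad\FF_k:=\cS\FF^{sp}_k\]
and
\[Q_{R,s}(u,v):=\sum_d(-1)^{\kappa\cdot d}\big(\gamma e^{\Phi(\hat d)}u_d,v_d\big)_X.\]
Let $L$ act on the $d$-th summand by $\kappa-\kappa\cdot d$. Thus $Q_{R,s+\lambda\kappa}=(Q_{R,s})_{\lambda L}$.
\end{definition}

\begin{proposition}\label{finite}
We have $L\FF_k\subseteq\FF_{k+1}$, and $Q_{R,s}$ polarizes $\FF$ for every $s\in\KK$.
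\end{proposition}
\begin{proof}
By Proposition \ref{window}, it is enough to identify Definition \ref{model} with the window of $\GG_R$. The matrices $\cS$ agree by Lemmas \ref{flow} and \ref{quasimap}. A coordinate of weight $\rho$ contributes to $e(N^-_{X_d})/e(N^+_{X_d})$ the factor
\[\frac{\prod_{k=1}^{D+\rho\cdot d}(\rho-k)}{\prod_{k=1}^{D-\rho\cdot d}(\rho+k)}=(-1)^{\rho\cdot d}\,\frac{\Gamma(1+\rho)}{\Gamma(1-\rho)}\,e^{\phi_D(\rho\cdot\hat d)}.\]
An equation contributes the inverse of the analogous factor with $\sigma_a$ and $D'$. By the Euler and normal sequences of $X$, the Gamma ratios multiply to $\gamma$. The rank of $N^-_{X_d}$ is $\kappa\cdot d$ plus an even constant. Finally, the second line of \eqref{Phi} gives the extra factor in the definition of the window, up to a positive constant.
\end{proof}

\section{Removing the truncation}\label{secest}
\subsection{Statement}
Fix $\omega\in\Lambda^*_{\RR}$, and a Hermitian norm on $H$ for which the $H^{p,p-\nu}$ are orthogonal. Let $\VV_{\infty}$ be the Hilbert space of $(u_d)_{d\in\Lambda}$ with $|u|^2:=\sum_de^{-\omega\cdot d}|u_d|^2<\infty$. Define $\cS$, $\FF^{sp}_k$ and $\FF_k$ on $\VV_{\infty}$ by the formulas of Definition \ref{model}, taking closures. By Lemma \ref{growth}, $\cS$ and $\cS^{-1}$ are bounded. Put
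\[Q_{\infty}(u,v):=\sum_{d\in\Lambda}(-1)^{\kappa\cdot d}e^{-\omega\cdot d}(\gamma e^{\omega}u_d,v_d)_X.\]

\begin{proposition}\label{limit}
There is $c>0$ such that for all $k$ and all $u\in\FF_k\subset\VV_{\infty}$,
\[\sup_{v\in\FF_k,\ |v|\leqslant1}|Q_{\infty}(u,v)|\geqslant c|u|.\]
\end{proposition}

In the rest of this section, positive constants $c,C$ and implied constants may depend on $X$ and $\omega$, but not on $R$ or $k$.

\subsection{The weights}
For $|u|\leqslant C_0R$, Stirling's formula gives $\phi_D'(u)=2\log D+O(1)$, with error $o(1)$ if $u$ is fixed and $R\to\infty$. The higher derivatives are $O(1/R)$. The same holds for $D'$. So $-d\Phi(0)=s-2(\log R)\kappa+s_0+o(1)$ for a constant $s_0\in\Lambda^*_{\RR}$. We take
\[s=\omega-s_0+(2\log R+\lambda)\kappa,\]
and write $\Phi_{\lambda}$ and $Q^{\lambda}$ for $\Phi$ and $Q_{R,s}$. For fixed $d$, we have
\begin{equation}\label{pointwise}
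\lim_{R\to\infty}e^{\Phi_0(\hat d)}=e^{-\omega\cdot d}e^{\omega}.
\end{equation}
Since $\kappa\in\KK$, Proposition \ref{finite} gives a constant $\lambda_0$ such that
\begin{equation}\label{range}
Q^{\lambda}\text{ polarizes }\FF\text{ for all }\lambda>\lambda_0-2\log R.
\end{equation}

Put
\[\theta(y):=\sum_{i=1}^r\left(\frac{R}{R-\ell_i\cdot y}+\frac{R}{R+\ell_i\cdot y}\right).\]

\begin{lemma}\label{weights}
The following hold for all $\lambda$ larger than a constant, with constants independent of $\lambda$.
\begin{enumerate}
\item The vectors $-d\Phi_{\lambda}(y)/(\lambda+\theta(y))$, for $y\in\Omega_R$, lie in a fixed compact subset of $\KK$.
\item At $d\in\Lambda\cap\Omega_R$, the derivatives of $\Phi_{\lambda}$ of orders $2,\ldots,n$ are $O(\theta(d))$.
\item If $d,d+\beta\in\Lambda\cap\Omega_R$ and $\beta\neq0$ is effective, then
\[\Phi_{\lambda}(d)-\Phi_{\lambda}(d+\beta)\geqslant c\big(\lambda|\beta|+\theta(d)+\theta(d+\beta)\big).\]
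\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from
\[-d\Phi_{\lambda}(y)=\lambda\kappa+\sum_i\left(\frac{m_+}{R-\ell_i\cdot y}+\frac{m_-}{R+\ell_i\cdot y}\right)\ell_i+O(1).\]
Part (2) holds because $R\pm\ell_i\cdot d\geqslant1$. By (1), the left side of (3) is at least $c|\beta|\int_0^1(\lambda+\theta(d+u\beta))\,du$. When $u$ is within $c'/|\beta|$ of an endpoint, for a small constant $c'$, the function $\theta$ is at least half its value at that endpoint. This gives (3).
\end{proof}

\subsection{Uniform bounds}
Let $\lambda_1>0$ be a large constant, to be chosen in the next proof. Put $\vartheta_d:=\lambda_1+\theta(d)$. For $\lambda\in\{0,\lambda_1\}$, define a norm on $\VV_R$ by
\[|u|_{\lambda}^2:=\sum_de^{\Phi_{\lambda}(d)}\,\big|\vartheta_d^{(n+\nu)/2-\pp}u_d\big|^2.\]
We apply Appendix \ref{app} to $(Q^{\lambda_1},\FF,L)$, with time $\lambda-\lambda_1$. This defines the $Q^{\lambda_1}$-orthogonal projections $\Pi_k(\lambda)$ onto $e^{(\lambda-\lambda_1)L/2}\FF_k$, the Hodge metric $h$, and the operator $B(\lambda)$. We write $\|\cdot\|$ and $\|\cdot\|_h$ for operator norms with respect to $|\cdot|_{\lambda_1}$ and $h$. Put $M(\lambda):=\max_k\|\Pi_k(\lambda)\|$.

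\begin{lemma}\label{UV}
We can choose $\lambda_1$, independent of $R$, so that the form $Q^{\lambda_1}$, its inverse, $M(\lambda_1)$ and $\|B(\lambda_1)\|_h$ are all bounded by a constant.
\end{lemma}
\begin{proof}
Use the coordinates $\hat u_d=e^{\Phi_{\lambda_1}(d)/2}\vartheta_d^{(n+\nu)/2-\pp}u_d$. By Lemma \ref{weights}(1) and (2), the $d$-th block of $Q^{\lambda_1}$ is
\[(-1)^{\kappa\cdot d}(e^{\omega_d}\hat u_d,\hat v_d)_X+O(1/\lambda_1),\]
with $\omega_d$ in a fixed compact subset of $\KK$. By Lemma \ref{classical}, for large $\lambda_1$ the form $Q^{\lambda_1}$ and its restrictions to the $\FF_k^{sp}$ are bounded with bounded inverses. These bounds do not depend on $\lambda_1$.

By Lemma \ref{weights}(3), the block of $\cS$ from $d$ to $d+\beta$ has norm at most $C\lambda_1^{n}e^{-c\lambda_1|\beta|}\|S_{\beta}\|$ for $\beta\neq0$. Summing over $\beta$, we see that $\|\cS-1\|\to0$ as $\lambda_1\to\infty$, uniformly in $R$. So we can fix $\lambda_1$ such that $\cS^{-1}$ and the inverses of the forms $Q^{\lambda_1}|_{\FF_k}$ are bounded. This bounds $M(\lambda_1)$.

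Next we compare the two norms, for any $\lambda$. Put $\pi_k:=\Pi_k-\Pi_{k-1}$. For $u\in\VV_R$ and $v\in\pi_k\VV_R$, we have
\begin{equation}\label{comparenorm}
|\pi_ku|_h\leqslant CM^{1/2}|u|_{\lambda_1}\qquad\text{and}\qquad|v|_{\lambda_1}\leqslant CM^{1/2}|v|_h.
\end{equation}
The first inequality holds because $|\pi_ku|_h^2=|Q^{\lambda_1}(\pi_ku,u)|$. The second follows from the first, because $Q^{\lambda_1}$ has bounded inverse and $Q^{\lambda_1}(v,u)=\pm h(v,\pi_ku)$.

Finally, write $L=\kappa-N$, where $N$ acts on the $d$-th summand by $\kappa\cdot d$. The operator $\cS N\cS^{-1}$ preserves $\FF$. Hence, at $\lambda=\lambda_1$,
\[\pi_{k+1}L\pi_k=\pi_{k+1}\big(\kappa+[\cS,N]\cS^{-1}\big)\pi_k .\]
Cup product with $\kappa$ is bounded. The blocks of $[\cS,N]$ are those of $\cS$ multiplied by $-\kappa\cdot\beta$, so $[\cS,N]$ is bounded too. With \eqref{comparenorm}, this bounds $\|B(\lambda_1)\|_h$.
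\end{proof}

\begin{lemma}\label{IR}
For large $R$, all $k$ and all $u\in\FF_k\subseteq\VV_R$, we have
\[\sup_{v\in\FF_k,\ |v|_0\leqslant1}|Q^0(u,v)|\geqslant c|u|_0.\]
\end{lemma}
\begin{proof}
The dimension of $\VV_R$ is $O(R^r)$, and $\gr_k\FF\neq0$ only if $k=O(R)$. By \eqref{range} and Lemma \ref{estimates}(2),
\[\log\|B(\lambda)\|_h\leqslant C\log R\qquad\text{at }\lambda=\lambda_0+2-2\log R.\]
At $\lambda=\lambda_1$ this logarithm is bounded above by a constant, by Lemma \ref{UV}. It is convex in $\lambda$ by Lemma \ref{estimates}(1). The two points are at distance $2\log R+O(1)$, so
\[\|B(\lambda)\|_h\leqslant C\qquad(0\leqslant\lambda\leqslant\lambda_1).\]
By Lemma \ref{toda} and \eqref{comparenorm}, we get $\|\Pi_k'(\lambda)\|\leqslant CM(\lambda)$ on this interval. Gronwall's inequality gives $M(0)\leqslant C$.

For $u$ in the image of $\Pi_k(0)$, we have $Q^{\lambda_1}(u,v)=Q^{\lambda_1}(u,\Pi_k(0)v)$. Hence the restriction of $Q^{\lambda_1}$ to $e^{-\lambda_1L/2}\FF_k$ has bounded inverse. The map $e^{-\lambda_1L/2}$ carries $Q^0$ to $Q^{\lambda_1}$. It is also a uniformly bounded isomorphism from $|\cdot|_0$ to $|\cdot|_{\lambda_1}$ with uniformly bounded inverse, because $e^{\lambda_1N/2}$ is an isometry and $e^{\pm\lambda_1\kappa/2}$ are bounded. The lemma follows.
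\end{proof}

\subsection{Proof of Proposition \ref{limit}}
By density, we may assume that $u=\cS a$ with $a\in\FF^{sp}_k$ finitely supported. For large $R$, the restriction $u^R$ of $u$ to $\Omega_R$ lies in $\FF_k\subseteq\VV_R$. By Lemma \ref{IR}, there is $v^R\in\FF_k$ with $|v^R|_0\leqslant1$ and $|Q^0(u^R,v^R)|\geqslant c|u^R|_0$.

For fixed $d$ we have \eqref{pointwise} and $\vartheta_d\to\lambda_1+2r$. After passing to a subsequence, $v^R$ therefore converges componentwise to some $v\in\VV_{\infty}$ with $|v|\leqslant C$. Also $\liminf|u^R|_0\geqslant c|u|$. Lemma \ref{weights}(3) gives
\begin{equation}\label{tail}
\Phi_0(d)-\Phi_0(d+\beta)\geqslant-C|\beta|+c\big(\theta(d)+\theta(d+\beta)\big)
\end{equation}
for effective $\beta\neq0$. With Lemma \ref{growth}, this shows that the tails of $u^R$ are small in $|\cdot|_0$, uniformly in $R$. The form $Q^0$ is block diagonal and bounded in this norm. Hence $Q^0(u^R,v^R)\to Q_{\infty}(u,v)$, and so $|Q_{\infty}(u,v)|\geqslant c|u|$.

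It remains to check that $v\in\FF_k$. Write $S(q)^{-1}=\sum q^{\beta}S'_{\beta}$. If $d$ and $d+\beta+\beta'$ lie in $\Omega_R$ with $\beta,\beta'$ effective, then so does $d+\beta$. Therefore
\[(\cS^{-1}v^R)_j=\sum_{\beta}S'_{\beta}v^R_{j-\beta}.\]
For fixed $j$, \eqref{tail} bounds $|v^R_{j-\beta}|$ by a constant times $e^{C|\beta|}$. So Lemma \ref{growth} allows us to pass to the limit in this sum. Since $\cS^{-1}v^R\in\FF^{sp}_k$, we get $\cS^{-1}v\in\FF_k^{sp}$. \hfill$\square$

\section{Proof of positivity for Fano toric complete intersections}\label{secfinal}
Let $\mathcal{H}$ be the Hardy space of $H$-valued functions on the unit disc. For each $\tau$, define a Hermitian form on $\mathcal{H}$ by
\[\mathcal{T}_{\tau}(a,b):=\oint G_{\tau}(\zeta)\big(a(\zeta),b(-\zeta)\big)\frac{d\zeta}{2\pi\sqrt{-1}\,\zeta}.\]
Up to the unitary operator $b(\zeta)\mapsto b(-\zeta)$, it is the Toeplitz operator with symbol $G_{\tau}$. It depends only on $q$, and does so norm-continuously.

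\begin{proposition}\label{invertible}
The form $\mathcal{T}_{\tau}$ is invertible for every $\tau\in\Lambda^*_{\CC}$.
\end{proposition}
\begin{proof}
Fix $\omega$. Let $\mathbb{T}$ be the compact torus of all $q$ with $|q^d|=e^{-\omega\cdot d/2}$, with its invariant probability measure. Grade $L^2(\mathbb{T};\mathcal{H})$ by giving $q^d\zeta^jH^{p,p-\nu}$ the degree $\kappa\cdot d+j+p$. For $a\in\FF_k^{sp}\subset\VV_{\infty}$, put
\[\tilde a(q,\zeta):=\sum_dq^d\zeta^{k-\kappa\cdot d-\pp}a_d .\]
This identifies $\FF_k^{sp}$ isometrically with the part of degree $k$. For $a\in\FF^{sp}_k$ and $b\in\FF_{k'}^{sp}$, formula \eqref{G} and the orthogonality of characters give
\[\int_{\mathbb{T}}\mathcal{T}_{\tau}(\tilde a,\tilde b)=\delta_{kk'}(-1)^kQ_{\infty}(\cS a,\cS b).\]
By Proposition \ref{limit}, the Hermitian form $\int_{\mathbb{T}}\mathcal{T}_{\tau}$ is thus invertible on $L^2(\mathbb{T};\mathcal{H})$. So $\mathcal{T}_{\tau}$ is invertible for almost every $q\in\mathbb{T}$, with a uniform bound on the inverse. By continuity, this holds for every $q\in\mathbb{T}$.
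\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A Toeplitz operator with real analytic matrix symbol is invertible if and only if the symbol has a Birkhoff factorization with trivial indices \cite{CG}. So, as matrices, $G_{\tau}=G_-g$, where $g$ is holomorphic and invertible near the closed unit disc, $g(0)=1$, and $G_-$ is holomorphic and invertible outside the disc. This factorization is unique. From $G_{\tau}(-\zeta)^*=G_{\tau}(\zeta)$ we obtain \eqref{birkhoff}, with a non-degenerate Hermitian form $h_{\tau}$.

The form $h_{\tau}$ is the restriction of $\mathcal{T}_{\tau}$ to $g^{-1}H$, which is the $\mathcal{T}_{\tau}$-orthogonal complement of $\zeta\mathcal{H}$. It is continuous in $\tau$, so its signature is constant. To compute it, take $\tau=-\lambda\kappa/2$, rescale $H$ by $\lambda^{\pp-(n+\nu)/2}$, and let $\lambda\to+\infty$. Then $G_{\tau}$ converges uniformly to $\big(e^{\kappa}\zeta^{\pp}a,(-\zeta)^{\pp}b\big)_X$. The Toeplitz form of this limit is the direct sum over $k$ of the forms $(-1)^k(e^{\kappa}-,-)_X$ on $\bigoplus_{p\leqslant k}H^{p,p-\nu}$, and multiplication by $\zeta$ is the inclusion of each summand into the next. By Lemma \ref{classical}, this form is invertible, and it is positive on the orthogonal complement of $\zeta\mathcal{H}$. Hence $h_{\tau}>0$ for large $\lambda$, and therefore for all $\tau$.
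\end{proof}

\begin{proof}[Proof of Corollary \ref{stokes}]
The Weil operator $(-1)^{\nu/2}$ is a real flat involution of $H^{ev}(X)$ which preserves the Poincar\'e pairing. Twist the pairing by it. By Theorem \ref{main} and Remark \ref{compare}, the resulting TERP structure is pure and polarized at $\tau+\lambda c_1(X)$ for all $\lambda\in\RR$. These are the rescalings in $z$ of the structure at $\tau$, so the latter induces a nilpotent orbit in the sense of Hertling and Sevenheck \cite{HS}. Mochizuki \cite[Section 9]{MTERP} proved their conjecture that such a structure is a mixed TERP structure. By definition, this includes the compatibility of its Stokes structure with its real structure.
\end{proof}

\appendix
\section{Results on the Toda flow}\label{app}
The next two lemmas are one-variable forms of the curvature computations of Griffiths and Schmid \cite{GS} and Simpson \cite{Simpson}. We include proofs because we need the dependence on the dimension.

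Let $\FF$ be a filtration of a finite-dimensional space $\VV$ with a Hermitian form $Q$. Let $L$ be a self-adjoint operator with $L\FF_k\subseteq\FF_{k+1}$. Suppose that $Q_{sL}$ polarizes $\FF$ for $s$ in an open interval $I$. Equivalently, $Q$ polarizes $e^{sL/2}\FF$.

Let $\Pi_k(s)$ be the $Q$-orthogonal projection onto $e^{sL/2}\FF_k$, and put $\pi_k:=\Pi_k-\Pi_{k-1}$. The \textit{Hodge metric} is $h:=\sum_k(-1)^kQ(\pi_k-,\pi_k-)$. Adjoints and norms in this appendix refer to $h$. Put
\[A:=\sum_k\pi_kL\pi_k,\qquad B_k:=\pi_{k+1}L\pi_k,\qquad B:=\sum_kB_k.\]
Since $L$ is $Q$-self-adjoint, we have $A=A^*$ and $L=A+B-B^*$. We identify $\pi_k\VV$ with $\gr_k\FF$ by $\pi_ke^{sL/2}$. In this frame $B$ is the map induced by $L$, so it does not depend on $s$.

\begin{lemma}\label{toda}
On $\VV$ we have $\Pi_k'=\frac12(B_k-B_k^*)$. On $\gr\FF$ we have
\[h'=h(A-,-)\qquad\text{and}\qquad A'=[B,B^*].\]
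Moreover, $\log|\Delta_k(Q_{sL})|$ is concave.
\end{lemma}
\begin{proof}
The image of $\Pi_k$ moves by $L/2$ and its kernel by $-L/2$. Hence $2\Pi_k'=(1-\Pi_k)L\Pi_k+\Pi_kL(1-\Pi_k)$, which is the first formula. It implies that $v(s)=\pi_ke^{sL/2}v_0$, for $v_0\in\FF_k$, satisfies $v'=\frac12(A+B+B^*)v$. For two such vectors we get $h(v,w)'=h(Av,w)$. Differentiating $h(Av,w)=(-1)^kQ(Lv,w)$ gives
\[h(Av,w)'=h(Av,Aw)-h(Bv,Bw)+h(B^*v,B^*w).\]
This is the formula for $A'$. Finally, $|\Delta_k|$ is a constant multiple of the determinant of $h$ on $\bigoplus_{i\leqslant k}\gr_i\FF$. So $(\log|\Delta_k|)''$ is the trace of $A'$ on this space, which is $-\tr B_k^*B_k$.
\end{proof}

\begin{lemma}\label{estimates}
Suppose $B\neq0$.
\begin{enumerate}
\item The function $\log\|B\|_h$ is convex on $I$.
\item If $[s-1,s+1]\subset I$, then $\|B(s)\|_h^2\leqslant8\sum_kk^2\dim\gr_k\FF$.
\end{enumerate}
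\end{lemma}
\begin{proof}
(1) Fix $s_0$, and write $h_0,A_0,A_0'$ for the values at $s_0$. Choose unit vectors $v,w$ with $Bv=\|B\|_hw$. For $t\in\CC$, put $v(t):=e^{-tA_0/2}v$ and $\xi(t):=h_0(e^{tA_0/2}-,w)$. Measure all norms at $s_0+\real t$. Then
\[\log\|B\|_h\geqslant\log|\xi(t)(Bv(t))|-\log|v(t)|-\log|\xi(t)|,\]
with equality at $t=0$. The first term on the right is harmonic near $0$. By Lemma \ref{toda}, the other two sum to
\[\tfrac14(\real t)^2\big(h_0(A'_0w,w)-h_0(A'_0v,v)\big)+O(|t|^3).\]
The expression in parentheses is $(\|B\|_h^2-|Bw|^2)+(\|B\|_h^2-|B^*v|^2)\geqslant0$. So the continuous function $\log\|B\|_h$ has, at each point, a smooth lower support function with non-negative Laplacian at that point. It is therefore subharmonic. As it depends only on $\real t$, it is convex.

(2) Put $b:=\tr B^*B$ and $K:=\sum_kk^2\dim\gr_k\FF$. With Hilbert--Schmidt norms, Lemma \ref{toda} gives
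\[b'=\langle[A,B],B\rangle\qquad\text{and}\qquad b''=|[A,B]|^2+|[B,B^*]|^2.\]
Also $b=\tr\big([B,B^*]\sum_kk\pi_k\big)\leqslant K^{1/2}|[B,B^*]|$. Hence $(\log b)''\geqslant b/K$. The function $b_0(s+x):=8K/(1-x^2)^2$ satisfies $(\log b_0)''\leqslant b_0/K$ and tends to infinity as $x\to\pm1$. So $b/b_0$ has an interior maximum, and there $b\leqslant b_0$. It follows that $b(s)\leqslant8K$.
\end{proof}

\end{document}
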